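\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Stabilization of Lipschitz Functions in Banach Spaces without $c_0$ or $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\ep>0$ there is a reflexive Banach space, containing no $\ell_p$, in which Gowers' Ramsey theorem for $c_0$ holds hereditarily up to $\ep$: every $1$-Lipschitz function on the sphere of any infinite dimensional subspace oscillates by at most $\ep$ on the sphere of a further infinite dimensional subspace. The examples are the duals of the Tsirelson spaces with parameter close to $1$. They are distortable, but none of their subspaces can be distorted by a factor greater than $1+\ep$. As a consequence there is a separable reflexive space containing no $\ell_p$ which is not distortable, and on whose sphere every uniformly continuous function stabilizes.
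\end{abstract}

\keywords{distortion, oscillation stability, Ramsey theory, Tsirelson space}
\subjclass{46B03, 46B20, 05D10}
\maketitle

\section{Introduction}

An old question in Banach space theory asks which unit spheres obey a pigeonhole principle. Throughout, spaces are real, and \emph{subspace} means closed infinite dimensional subspace. A function $f$ on the unit sphere $S_X$ \emph{stabilizes} if for every $\ep>0$ there is a subspace $Z$ such that the oscillation of $f$ on $S_Z$ is at most $\ep$. The space $X$ is \emph{$\lambda$-distortable} if it has an equivalent norm $|\cdot|$ with $\sup\{|x|/|y|:x,y\in S_Z\}\ge\lambda$ for every subspace $Z$. It is \emph{distortable} if this holds for some $\lambda>1$, that is, if some equivalent norm fails to stabilize. It is \emph{arbitrarily distortable} if this holds for all $\lambda$.

R.C.~James \cite{J} proved that $c_0$ and $\ell_1$ are not distortable. V.D.~Milman \cite{Mi} proved that a space with no distortable subspace contains $c_0$ or some $\ell_p$, so that Tsirelson's example \cite{T} produced the first distortable spaces. W.T.~Gowers \cite{G1} showed that on the sphere of $c_0$ all Lipschitz functions stabilize. Odell and Schlumprecht \cite{OS1} showed that this fails for $\ell_1$, and that $\ell_p$ is arbitrarily distortable for $1<p<\infty$. Together these results read as follows.

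\begin{thm}[\cite{J}, \cite{Mi}, \cite{G1}, \cite{OS1}]
Let $X$ be an infinite dimensional Banach space.
\begin{itemize}
\item[(a)] All Lipschitz functions on the spheres of all subspaces of $X$ stabilize if and only if every subspace of $X$ contains $c_0$.
\item[(b)] No subspace of $X$ is distortable if and only if every subspace of $X$ contains $c_0$ or $\ell_1$.
\end{itemize}
\end{thm}

Odell and Schlumprecht later found a rigidity of the same kind at the level of single sequences \cite{OS2}. Every separable space has an equivalent norm $|\cdot|$ in which each normalized weakly null sequence with $\lim_m\lim_n|x_m+x_n|=1$ has a subsequence equivalent to the unit vector basis of $c_0$. There are companion statements for $\ell_1$ and for reflexivity. Thus behavior which survives every renorming \emph{exactly} can only come from a classical sequence space.

This leaves two questions. Is there a gap, that is, an $\ep>0$ such that stabilization to within $\ep$ in all subspaces already forces $c_0$ or some $\ell_p$ to embed? And does exact stabilization on $X$ itself, with nothing assumed about its subspaces, force this?

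Earlier work on the first question has concerned norms, and has aimed at an infinite gap. Schlumprecht \cite{S} asked whether every distortable space is arbitrarily distortable. Milman and Tomczak-Jaegermann asked whether a space containing neither $c_0$ nor $\ell_1$ has an arbitrarily distortable subspace (see the end of \cite{Ma}, and \cite[Problem 11]{DLT}). By \cite{MT}, \cite{Ma} and \cite{To}, a counterexample has an asymptotic $\ell_p$ or $c_0$ subspace with an unconditional basis, and contains $\ell_1^n$'s uniformly. Further restrictions appear in \cite{OTW} and \cite{P}, and in \cite{OT} a natural family of norms is shown not to distort Tsirelson's space arbitrarily.

We shall answer both questions in the negative, for arbitrary Lipschitz functions. For $0<\theta<1$ let $T_\theta$ be the completion of $c_{00}$ under the norm satisfying
\[
\|v\|_T=\max\Big\{\|v\|_\infty,\ \theta\sup\sum_{i=1}^n\|E_iv\|_T\Big\}.
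\]
The supremum is over all $n$ and all intervals $n\le E_1<\dots<E_n$ of $\N$, and $Ev$ is the restriction of $v$ to $E$. This space is reflexive and its unit vector basis is $1$-unconditional (\cite{FJ}, \cite{CS}). Let $X_\theta=T_\theta^*$, with the dual basis and the dual norm $\|\cdot\|$. By duality,
\begin{equation}\label{c0}
\Big\|\sum_{i=1}^n x_i\Big\|\le\theta^{-1}\max_i\|x_i\|
\qquad\text{if } n\le\supp x_1<\dots<\supp x_n .
\end{equation}
So $X_\theta$ contains no $\ell_p$, and being reflexive it does not contain $c_0$.

\begin{main}
Let $0<\ep<1$ and $1-\ep/500\le\theta<1$. Let $Y$ be any subspace of $X_\theta$.
\begin{itemize}
\item[a)] If $S_Y=A_1\cup\dots\cup A_m$, then there are $i\le m$ and a subspace $Z\subseteq Y$ such that $\dist(x,A_i)\le\ep$ for all $x\in S_Z$.
\item[b)] If $f:S_Y\to\mathbb R$ is $1$-Lipschitz, then there is a subspace $Z\subseteq Y$ such that $|f(x)-f(y)|\le\ep$ for all $x,y\in S_Z$.
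\item[c)] If $|\cdot|$ is any equivalent norm on $Y$, then there is a subspace $Z\subseteq Y$ such that $|x|\le(1+\ep)|y|$ for all $x,y\in S_Z$.
\end{itemize}
\end{main}

The proof occupies \S2. In \S3 we take a sum of the spaces $X_\theta$ and obtain a separable reflexive space, containing no $\ell_p$, on whose sphere all uniformly continuous functions stabilize. We also show that the error in the Main Theorem has the right order in $1-\theta$, that the equality in the $c_0$ theorem of \cite{OS2} cannot be relaxed, and that a) extends from vectors to analytic sets of infinite block bases.

\section{Proof of the Main Theorem}

The only partition theorem we need is that of Nash-Williams.

\begin{thm}[\cite{NW}]
Let $\mathcal T$ be a family of finite subsets of $\N$, none of which is a proper initial segment of another. If $\mathcal T$ is finitely colored, then every infinite $M_0\subseteq\N$ has an infinite subset $M$ such that all members of $\mathcal T$ contained in $M$ have the same color.
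\end{thm}

We shall attach a vector $u(t)$ to each member $t$ of a class of finite trees of integers. The theorem above gives all these vectors one color. The work lies in showing that a linear combination of such vectors is close to a positive multiple of a single one, which is done by taking the trees apart and reassembling them.

Three ingredients have familiar sources. Slowly varying weights and alternating signs are standard devices for $c_0$, as in \cite{G1}; here they run along the branches of a tree. The lower estimate in Lemma 2.1 is the usual computation with rapidly increasing averages (cf.\ \cite{S}, \cite{OTW}). The passage from the absence of an infinite sequence to a compact family is the idea behind Bourgain's index \cite{B}.

Fix $\theta\ge 99/100$ and put
\[
\delta=1-\theta,\qquad q=-\theta .
\]
Fix integers $k\ge1/\delta$ and $L$ with $\theta^L\le\delta$. Let $(z_n)$ be a normalized block basis in $X_\theta$. Dropping its first term, we assume $n<\min\supp z_n$. Choose an infinite set $M_0\subseteq\N$ so sparse that
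\[
\min M_0\ge 2L,\qquad \prod_{n\in M_0}\Big(1+\frac{3r(n)}n\Big)\le\theta^{-1}.
\]
Here $r(\min M_0)=1$, and otherwise $r(n)=\max\supp z_{n'}$, where $n'$ is the predecessor of $n$ in $M_0$.

Let $t$ be a finite nonempty subset of $M_0$ with the structure of a rooted tree. For $n\in t$ let $a_t(n)$ be the set of proper ancestors of $n$, let $d_t(n)=|a_t(n)|$ be its depth, and let $t[n]$ be the subtree formed by $n$ and its descendants. We reserve the word \emph{tree} for those $t$ which satisfy:
\begin{itemize}
\item each node is smaller than its descendants, and $t[c]<t[c']$ whenever $c<c'$ are siblings;
\item each node $n$ has at most $n$ children.
\end{itemize}
The first condition says that the natural order of $t$ is its depth-first order. A tree is \emph{full} if every node $n$ which is not a leaf has exactly $n$ children.

\begin{lemma}
Let $t$ be a tree.
\begin{itemize}
\item[a)] If $|c_n|\le1$ for $n\in t$, then $\big\|\sum_{n\in t}c_n\theta^{d_t(n)}z_n\big\|\le\theta^{-1}$.
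\item[b)] If $t$ is full, then $\big\|\sum_{n\text{ a leaf of }t}\theta^{d_t(n)}z_n\big\|\ge\theta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $n$ be the root. By induction on the size of $t$, the vector is a sum of at most $n+1$ successive vectors of norm at most $1$, supported after $n$. Apply \eqref{c0}.

b) For $v\in T_\theta$ let $\rho_r(v)=\sup\sum_i\|E_iv\|_T$, the supremum being over families of at most $r$ successive intervals. Suppose that $v_1<\dots<v_m$, that $\|v_1\|_T\le B$, and that $\rho_{\max\supp v_{j-1}}(v_j)\le B$ for $j\ge2$. Then
\begin{equation}\label{ris}
\|v_1+\dots+v_m\|_T\le B(1+\theta m).
\end{equation}
Indeed, the supremum norm of the sum is at most $B$. Given $p\le E_1<\dots<E_p$, let $v_j$ be the first vector whose support meets $\bigcup E_i$. Then $\theta\sum_i\|E_iv_j\|_T\le B$. Since $p\le\max\supp v_j$, each later vector contributes at most $\theta B$.

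For a leaf $n$ of $t$ choose $v_n\in S_{T_\theta}$ with $\supp v_n\subseteq\supp z_n$ and $z_n(v_n)=1$. For any other node put $v_n=(\theta n)^{-1}\sum_c v_c$, where $c$ runs over the $n$ children of $n$. We claim that
\[
\rho_{r(n)}(v_n)\le\theta^{-1}\prod_{m\in M_0,\ m\ge n}\Big(1+\frac{3r(m)}m\Big).
\]
For a leaf this holds because $r(n)\le n\le\min\supp v_n$. Assume it for the children of $n$, and let $B$ be the right side with the factor $m=n$ omitted. Take at most $r=r(n)$ successive intervals, the $i$-th of which meets the supports of $m_i$ of the vectors $v_c$. Then $\sum m_i\le n+r$. Applying \eqref{ris} within each interval gives
\[
\rho_r(v_n)\le\frac{B\,(r+\theta(n+r))}{\theta n}\le B\Big(1+\frac{3r}n\Big),
\]
which is the claim. Hence the vector attached to the root has norm at most $\theta^{-2}$. The functional in b) takes the value $1$ on it.
\end{proof}

A finite set $F$ is a \emph{Schreier set} if $F=\emptyset$ or $|F|\le\min F$. A hereditary family of finite sets is compact in $2^\N$ exactly when no infinite set has all of its finite subsets in the family. Until the end of Lemma 2.6, $\G$ is an arbitrary compact hereditary family of finite sets which contains the Schreier sets. It will be specified afterwards.

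Let $\kappa(F)$ be the least number of members of $\G$ needed to cover the finite set $F$. Then
\begin{equation}\label{kappa}
\kappa(F)\le\kappa(F\cup G)\le\kappa(F)+1\qquad(G\in\G).
\end{equation}
The family $\{F:\kappa(F)\le r\}$ is a continuous image of $\G^r$, and so is compact. Thus $\kappa$ is unbounded on the initial segments of any infinite set.

For a full tree $t$ define the \emph{weight} $w_t(n)$ of a node, the vector $u(t)$, and the \emph{height} $h(t)$ by
\begin{gather*}
w_t(n)=\max\Big\{0,\ 1-\frac{|\kappa(a_t(n))-k-1|}k\Big\},\qquad
u(t)=\sum_{n\in t}q^{d_t(n)}w_t(n)z_n,\\
h(t)=\min\{\kappa(a_t(n)):n\text{ a leaf of }t\}.
\end{gather*}
The weight vanishes if $a_t(n)\in\G$ or if $\kappa(a_t(n))>2k$. A change of $1$ in $\kappa$ changes it by at most $1/k\le\delta$. Note also that if $h(t)\ge2$, then every leaf has depth greater than $\min t$, since its ancestors do not form a Schreier set.

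\begin{lemma}\leavevmode
\begin{itemize}
\item[a)] For every $H\in\N$, each infinite $I\subseteq M_0$ contains a full tree of height $H$.
\item[b)] If $t$ is full and $h(t)>2k$, then $\theta^2\le\|u(t)\|\le\theta^{-1}$.
\item[c)] If $S_{[z_n]}=A_1\cup\dots\cup A_m$, then there are $i\le m$ and an infinite $M\subseteq M_0$ such that $u(t)/\|u(t)\|\in A_i$ for every full tree $t\subseteq M$ with $h(t)>2k$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Call a full tree $t$ \emph{$H$-exact} if its leaves are precisely the nodes $n$ with $\kappa(a_t(n))\ge H$. Place the elements of $I$ one at a time in depth-first order, giving $n$ no children if $\kappa$ of its set of ancestors is at least $H$, and $n$ children otherwise. If this never ended, K\"onig's lemma would give an infinite branch on whose initial segments $\kappa<H$. So it ends with an $H$-exact tree, which has height $H$. No choices were made, so this is the only $H$-exact tree on an initial segment of $I$.

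b) Along each branch $\kappa(a_t(n))$ starts at $0$ and grows by steps of $0$ or $1$. Truncate each branch at its first node with $\kappa(a_t(n))=k+1$. The result is a full tree whose leaves have weight $1$ in $t$. Now use Lemma 2.1 and $1$-unconditionality.

c) By the uniqueness in a), a $(2k+1)$-exact tree is determined by its set of nodes, and none of these sets is a proper initial segment of another. Color such a tree $t$ by an $i$ with $u(t)/\|u(t)\|\in A_i$, and apply the theorem of Nash-Williams. Any full tree of height greater than $2k$ can be truncated to a $(2k+1)$-exact tree without changing $u(t)$.
\end{proof}

A \emph{cut} of $t$ is a set $C$ of nodes which meets each path from the root to a leaf exactly once. It is \emph{shallow} if $a_t(c)\in\G$ for all $c\in C$. This is automatic if all nodes of $C$ have depth at most $\min t$.

\begin{lemma}
If $C$ is a shallow cut of a full tree $t$, then
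\[
\Big\|u(t)-\sum_{c\in C}q^{d_t(c)}u(t[c])\Big\|\le\delta/\theta
\qquad\text{and}\qquad h(t)-1\le\min_{c\in C}h(t[c])\le h(t).
\]
\end{lemma}

\begin{proof}
Proper ancestors of nodes of $C$ have weight $0$. For $n\in t[c]$ we have $a_t(n)=a_{t[c]}(n)\cup a_t(c)$. By \eqref{kappa} this gives the statement on heights, and also $|w_t(n)-w_{t[c]}(n)|\le\delta$. Apply Lemma 2.1 a).
\end{proof}

The next lemma merges several trees into one. Room for the extra trees is made by displacing subtrees further and further down, until the displaced part is small enough to be thrown away.

\begin{lemma}
Let $t_1<\dots<t_m$ be full trees of height at least $H\ge2$, with $m\le\min t_1$. Then there is a full tree $t\subseteq\bigcup t_i$ with $h(t)\ge H$ and
\[
\Big\|u(t)-\sum_{i=1}^mu(t_i)\Big\|\le5\delta .
\]
\end{lemma}

\begin{proof}
Let $\nu_0$ be the root of $t_1$. For $0\le j<L$ let $\nu_{2j+1}$ be the last child of $\nu_{2j}$, and let $\nu_{2j+2}$ be the first child of $\nu_{2j+1}$. These nodes exist because all leaves have depth greater than $2L$. Let $\Gamma_0$ be the list $t_2,\dots,t_m$. For $1\le j\le L$ let $\Gamma_j$ be the list of subtrees rooted at the $m-1$ siblings which follow $\nu_{2j}$.

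Delete $\Gamma_L$, and for each $0\le j<L$ reattach the roots of $\Gamma_j$ as the last children of $\nu_{2j+1}$. The node $\nu_{2j+1}$ loses the roots of $\Gamma_{j+1}$ and gains those of $\Gamma_j$, so it keeps its number of children. The depth-first order is unchanged, since $\Gamma_j$ came immediately after $t_1[\nu_{2j}]$, and $t_1[\nu_{2j+1}]$ is a final segment of $t_1[\nu_{2j}]$. We thus obtain a full tree $t$, and its leaves are leaves of the $t_i$'s.

A node in $\Gamma_j$, $j<L$, has acquired the two additional ancestors $\nu_{2j},\nu_{2j+1}$, which form a Schreier set. The ancestors of the other nodes of $t$ are unchanged. So $h(t)\ge H$. Moreover, if $n\in t$ had depth $d$ in its original tree, then the coefficient of $z_n$ has changed by at most
\[
\theta^d(1-q^2+\delta)\le3\delta\theta^d .
\]
By Lemma 2.1 a) and \eqref{c0}, these changes have total norm at most $3\delta\theta^{-2}$. For the same reason the deleted part has norm at most $\theta^{2L}\theta^{-2}\le\delta\theta^{-2}$. Finally $4\theta^{-2}\le5$.
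\end{proof}

\begin{lemma}
Let $H\ge3$.
\begin{itemize}
\item[a)] Let $t_0<\dots<t_p$ be full trees of height at least $H$, and let $0=e_0<\dots<e_p\le L$ be integers. Then there is a full tree $t\subseteq\bigcup t_i$ with $h(t)\ge H-1$ and
\[
\Big\|u(t)-\sum_{i=0}^pq^{e_i}u(t_i)\Big\|\le8\delta .
\]
\item[b)] If $t$ is a full tree of height at least $H$, then there is a full tree $t'$, with nodes in $t$, such that $h(t')\ge H-1$ and $\|u(t)-q\,u(t')\|\le6\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
a) For $i<p$ let $\mu_i$ be the node of depth $e_{i+1}-e_i-1$ on the rightmost branch of $t_i$. Let $C_i$ consist of the nodes of $t_i$ which are not on the path from the root to $\mu_i$ but whose parent is. Let $C_p$ consist of the root of $t_p$. Each $C_i$ is a shallow cut of $t_i$, so the subtrees rooted in it have height at least $H-1$.

For each $i<p$ do two things. Merge the subtrees rooted at the first two children of $\mu_i$ into one, by Lemma 2.4. Then attach the root of $t_{i+1}$ as a new last child of $\mu_i$. The result is a full tree $t$ in which the root of $t_i$ has depth $e_i$.

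After the merging, the $C_i$'s together form a cut of $t$. Its nodes have depth at most $L$, so it is shallow. By Lemma 2.3, $h(t)\ge H-1$ and $u(t)$ is within $\delta/\theta$ of the sum over this cut. The part of that sum which comes from $C_i$ differs from $q^{e_i}u(t_i)$ by a vector in $[z_n:n\in t_i]$ of norm at most $\delta/\theta+5\delta$. By \eqref{c0} the total error is at most
\[
\delta/\theta+(\delta/\theta+5\delta)/\theta\le8\delta .
\]

b) Let $t'$ be obtained by merging the subtrees rooted at the children of the root of $t$. By Lemmas 2.3 and 2.4, $h(t')\ge H-1$ and the error is at most $\delta/\theta+5\theta\delta\le6\delta$.
\end{proof}

We can now treat general linear combinations. Given an infinite $M\subseteq M_0$, choose full trees $s_1<s_2<\cdots$ contained in $M$, each of height $2k+4$. Do this so that each node $n$ of $s_j$ has a \emph{reserve} $R_n\subseteq M$, meaning a set with
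\[
|R_n|=jL\le\min R_n,\qquad R_n<n,
\]
which lies after all nodes of $\bigcup_is_i$ smaller than $n$. It suffices to apply Lemma 2.2 a), for each $j$ in turn, to a sufficiently late and sparse subset of $M$. Put
\[
y_j=u(s_j),\qquad p_j=\max s_j,\qquad p_0=0 .
\]

\begin{lemma}
Let $N\in\N$. Assume that $\G$ contains every $F\subseteq[1,p_N]$ for which all the sets $F\cap(p_{j-1},p_j]$, $j\le N$, are Schreier sets. Then for every nonzero $x\in[y_1,\dots,y_N]$ there is a full tree $t\subseteq M$ with $h(t)>2k$ and
\[
\Big\|\frac x{\|x\|}-\frac{u(t)}{\|u(t)\|}\Big\|\le104\,\delta .
\]
\end{lemma}

\begin{proof}
We may assume that $x=\sum_{j\le N}\alpha_jy_j$ has norm $1/2$. Then $|\alpha_j|\le1$ by Lemma 2.2 b).

\smallskip\noindent\emph{Step 1: Rounding.}
If $\alpha_j\ne0$, choose an integer $d_j\ge0$ such that $q^{d_j}$ has the sign of $\alpha_j$ and $\theta^2|\alpha_j|<\theta^{d_j}\le|\alpha_j|$. Put
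\[
J=\{j\le N:\alpha_j\ne0,\ d_j\le jL\},\qquad x'=\sum_{j\in J}q^{d_j}y_j .
\]
For $j\notin J$ we have $|\alpha_j|\le\delta^j/\theta$. By $1$-unconditionality, $\|x'\|\le1/2$ and
\[
\|x-x'\|\le\tfrac12(1-\theta^2)+\theta^{-2}\sum_{j\ge1}\delta^j\le3\delta .
\]
In particular $J\ne\emptyset$.

\smallskip\noindent\emph{Step 2: Rebuilding.}
We keep a list of pairs $(g,d)$, where $g$ is a tree and $d$ is an integer called its \emph{level}. At the start the list is $((s_j,d_j))_{j\in J}$. We also keep a tree under construction, some of whose positions are vacant. At the start it consists of one vacancy, at depth $0$.

As long as the list is nonempty and there is a vacancy, let $(g,d)$ be the first pair, let $c$ be the root of $g$, and let $d'$ be the depth of the first vacancy in depth-first order.
\begin{itemize}
\item[(i)] If $d=d'$, remove the pair from the list and graft $g$ into the vacancy.
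\item[(ii)] If $d<d'$, discard $c$ and replace the pair by the subtrees rooted at the children of $c$, in order, each with level $d+1$.
\item[(iii)] If $d>d'$, fill the vacancy with the least unused $n\in R_c$, and give $n$ exactly $n$ vacancies as children.
\end{itemize}

Every pair has the form $(s_j[c],\,d_j+d_{s_j}(c))$. No rule creates a level or a vacancy depth greater than $\max(d,d')$. Hence, while $s_j$ is being processed, the levels of its pieces and the depths of all vacancies are at most $jL$. It follows that $d_{s_j}(c)\le jL\le\min s_j$. Thus $a_{s_j}(c)$ is a Schreier set, $c$ is not a leaf, and $w_{s_j}(c)=0$. In particular (ii) can always be carried out. Rule (iii) is applied at most $jL$ times in succession and is then followed by (i), so the reserve suffices. Rules (i) and (ii) decrease the number of nodes in the list, so the procedure stops.

Integers were placed in increasing order, always at the first vacancy. So the filled positions form a tree $\tau\subseteq M$. It consists of reserve nodes and grafted trees, and each grafted tree has height at least $2k+3$ by \eqref{kappa}. If $n\in s_j$ lies in a grafted tree, then
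\begin{equation}\label{depth}
d_\tau(n)=d_j+d_{s_j}(n).
\end{equation}

Let $c$ be a reserve node of $\tau$ or the root of a grafted tree. Then $a_\tau(c)$ consists of reserve nodes. Those in $(p_{j-1},p_j]$ are at least $jL$ and have distinct depths less than $jL$, so they form a Schreier set. By the hypothesis of the lemma, $a_\tau(c)\in\G$.

Suppose in addition that there is no vacancy below $c$. Then $t=\tau[c]$ is full, and the roots of the grafted trees in it form a shallow cut. Hence $h(t)\ge2k+3$, and the reserve nodes have weight $0$ in $t$. If $n$ lies in a grafted tree $g\subseteq t\cap s_j$, then $\kappa(a_t(n))$ and $\kappa(a_{s_j}(n))$ both exceed $\kappa(a_g(n))$ by $0$ or $1$. Therefore
\begin{equation}\label{weight}
|w_t(n)-w_{s_j}(n)|\le\delta .
\end{equation}

Suppose that no vacancy is left. Then the last paragraph applies to $t=\tau$. By \eqref{depth}, \eqref{weight} and Lemma 2.1 a), $u(\tau)$ is within $\delta/\theta$ of the natural projection of $x'$ onto $[z_n:n\in\tau]$. Lemma 2.2 b) gives $\theta^2\le1/2+\delta/\theta$, which is false. So a vacancy remains, and the list is empty.

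\smallskip\noindent\emph{Step 3: Merging.}
Let $\nu_0<\dots<\nu_{b-1}$ be the ancestors of the first remaining vacancy. They are reserve nodes. For $1\le l\le b$ let $\mathcal S_l$ be the set of subtrees of $\tau$ rooted at those children of $\nu_{l-1}$ which are not among the $\nu_i$'s. For $l>b$ let $\mathcal S_l=\emptyset$. These subtrees have no vacancies, so they are full and of height at least $2k+3$. They are successive, and together they contain all the grafted trees. Since discarded nodes had weight $0$, \eqref{depth}, \eqref{weight} and Lemma 2.1 a) give
\[
\Big\|x'-\sum_{l\ge1}q^l\sum_{t\in\mathcal S_l}u(t)\Big\|\le\delta/\theta .
\]
If $b>L$, then Lemma 2.1 a) for $\tau[\nu_L]$ shows that the terms with $l>L$ have a sum of norm at most $\theta^L/\theta\le\delta/\theta$. Hence
\[
\Big\|x-\sum_{l=1}^Lq^l\sum_{t\in\mathcal S_l}u(t)\Big\|\le6\delta .
\]
In particular $\Lambda=\{l\le L:\mathcal S_l\ne\emptyset\}$ is nonempty.

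For $l\in\Lambda$ the set $\mathcal S_l$ has at most $\nu_{l-1}$ members, all lying after $\nu_{l-1}$. By Lemma 2.4 they can be merged into a single tree $t_l$ of height at least $2k+3$. By \eqref{c0},
\[
\Big\|x-\sum_{l\in\Lambda}q^lu(t_l)\Big\|\le6\delta+5\delta/\theta\le12\delta .
\]
Let $e=\min\Lambda$. Lemma 2.5 a) yields a full tree $t\subseteq M$ with $h(t)\ge2k+2$ and $\|x-q^eu(t)\|\le20\delta$. If $e$ is odd, apply Lemma 2.5 b) as well. In either case we obtain $\lambda>0$ and a full tree $t\subseteq M$ with $h(t)>2k$ and $\|x-\lambda u(t)\|\le26\delta$. Normalizing the two vectors multiplies this bound by at most $2/\|x\|=4$.
\end{proof}

No compact family satisfies the hypothesis of Lemma 2.6 for all $N$. It remains to choose $\G$, depending on the cover, so that the hypothesis holds for as long as it is needed.

\begin{lemma}
If $S_{[z_n]}=A_1\cup\dots\cup A_m$, then there are $i\le m$ and a block subspace $Z$ of $[z_n]$ such that $\dist(x,A_i)\le104\,\delta$ for all $x\in S_Z$.
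\end{lemma}

\begin{proof}
Let $Q$ be the set of nonzero finite sums $\sum c_nz_n$ with
\[
c_n\in\{q^dj/k:\ d=0,\dots,n,\ \ j=0,\dots,k\}.
\]
Whatever $\G$ may be, $Q$ contains all nonzero vectors $u(t)$. Call a finite block sequence in $Q$ \emph{good} if, for some $i$, every unit vector of its span has distance at most $104\,\delta$ from $A_i$. The empty sequence is good, and subsequences of good sequences are good. If some infinite block sequence has only good initial segments, then one $i$ serves for all of them and we are done. Assume that there is no such sequence.

Let $\F$ be the family of sets $\{n_1<\dots<n_r\}$, $r\ge0$, for which there is a good sequence $(x_1,\dots,x_r)$ with $x_j\in[z_n:n_{j-1}<n\le n_j]$, where $n_0=0$. This family is hereditary. Each of these spans contains only finitely many elements of $Q$. So by K\"onig's lemma and our assumption, $\F$ is compact.

Let $\G$ be the family of finite sets $F$ for which there is $\{n_1<\dots<n_r\}\in\F$ such that
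\[
F\cap(0,n_1],\quad\dots,\quad F\cap(n_{r-1},n_r],\quad F\cap(n_r,\infty)
\]
are all Schreier sets. It is hereditary and, taking $r=0$, contains the Schreier sets. To see that it is compact, suppose that all initial segments of an infinite set $I$ belong to $\G$. A subsequence of their witnesses in $\F$ converges to a finite set $P$. Then $I\cap(\max P,R]$ is a Schreier set for every $R$ (with $\max\emptyset=0$), which is impossible.

Use this $\G$ to define $u$. Take $M$ and $i$ from Lemma 2.2 c), and choose $s_j$, $y_j$, $p_j$ in $M$ as before Lemma 2.6. Let $N$ be least such that $(y_1,\dots,y_N)$ is not good. Then $\{p_1,\dots,p_{N-1}\}\in\F$, so the hypothesis of Lemma 2.6 holds for this $N$. That lemma and the choice of $M$ show that $(y_1,\dots,y_N)$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Here $\delta\le\ep/500$.

a) There are a normalized block basis $(z_n)$ and a linear map $U:[z_n]\to Y$ with $\|Ux-x\|\le\delta\|x\|/4$. The map $x\mapsto Ux/\|Ux\|$ moves unit vectors by at most $\delta/2$. Pull the cover back by this map, apply Lemma 2.7, and take the image under $U$ of the resulting subspace. This proves a) with $105\,\delta$ in place of $\ep$.

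b) Cover the range of $f$ by finitely many intervals of length $\delta$ and apply a) to their preimages. On the resulting sphere the oscillation of $f$ is at most $211\,\delta$.

c) For a subspace $V\subseteq Y$ let $\beta(V)=\sup\{|x|:x\in S_V\}$. The infimum of these numbers is positive. Choose $V$ such that $\beta(Z)\ge(1-\delta)\beta(V)$ for every subspace $Z\subseteq Y$. On $S_V$ the function $|\cdot|$ is $\beta(V)$-Lipschitz. By the proof of b), its oscillation on the sphere of some $Z\subseteq V$ is at most $211\,\delta\beta(V)$. Hence
\[
(1-212\,\delta)\beta(V)\le|x|\le\beta(V)\qquad(x\in S_Z),
\]
and $(1-212\,\delta)^{-1}\le1+\ep$.
\end{proof}

\section{Corollaries}

Our first corollary settles the second question of the introduction. Milman's theorem is sometimes quoted as saying that a space which is not distortable contains $c_0$ or some $\ell_p$. The corollary shows that the hypothesis has to be imposed on all subspaces.

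\begin{cor}
There is a separable reflexive space $X$ with an unconditional basis, containing no $\ell_p$, such that every uniformly continuous function on $S_X$ stabilizes. In particular $X$ is not distortable.
\end{cor}

\begin{proof}
Let $\theta_n\uparrow1$, and let $X$ be the sum of the spaces $X_{\theta_n}$ with respect to the unit vector basis of $T_{1/2}$. It is reflexive and has an unconditional basis. Let $Y$ be a subspace of $X$. If some coordinate projection is not strictly singular on $Y$, then a subspace of $Y$ embeds into some $X_{\theta_n}$. Otherwise a gliding hump argument gives a sequence in $Y$ equivalent to a block basis of $T_{1/2}$. In neither case is $Y$ isomorphic to an $\ell_p$.

A uniformly continuous function on $S_X$ is bounded. Cover its range by finitely many short intervals, and apply part a) of the Main Theorem to their preimages in the sphere of $X_{\theta_n}$, with $n$ large.
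\end{proof}

Next we show that distortion can be arbitrarily small without disappearing. This includes negative answers to the questions of Schlumprecht and of Milman and Tomczak-Jaegermann recalled in \S1. The lower bound is the dual form of the well known distortion of Tsirelson's space (see \cite{OTW}).

\begin{cor}
Let $1-1/500<\theta<1$. Then every subspace of $X_\theta$ is $\lambda$-distortable for all $\lambda<1/\theta$, and no subspace is $\lambda$-distortable for any $\lambda>1+500(1-\theta)$.
\end{cor}

\begin{proof}
The second assertion is part c) of the Main Theorem. For the first, let $|\cdot|_m$ be the norm on $X_\theta$ dual to the norm $\rho_m$ from the proof of Lemma 2.1. It is an equivalent norm with $|x|_m\le\|x\|$, and $|y_1+\dots+y_m|_m\le\max\|y_i\|$ whenever $y_1<\dots<y_m$.

Fix a block subspace and $\eta>0$. By \eqref{c0} and James' blocking argument \cite{J}, for each $n$ it contains unit vectors $x_1<\dots<x_n$ whose sum $y$ has norm at most $1+\eta$. Let $v$ be the average of norming functionals of the $x_i$'s, each supported in $\supp x_i$. Then $y(v)=1$ and $\rho_r(v)\le1+r/n$. So for any prescribed $r$ we may arrange that $\rho_r(v)\le1+\eta$.

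Taking $r=m$ gives $|y|_m\ge(1+\eta)^{-2}\|y\|$. On the other hand, choose $m$ successive pairs $(y_i,v_i)$ of this kind, using $r=\max\supp v_{i-1}$ for $i\ge2$. By \eqref{ris},
\[
\Big\|\sum y_i\Big\|\ge\frac m{(1+\eta)(1+\theta m)},\qquad\text{while}\qquad\Big|\sum y_i\Big|_m\le1+\eta .
\]
Thus on the sphere of every block subspace, and by perturbation of every subspace, $|\cdot|_m$ has supremum $1$ and infimum at most $\theta+1/m$.
\end{proof}

\begin{remark}
The norms $|\cdot|_m$ are $1$-Lipschitz. So the best possible error in each part of the Main Theorem is of order $1-\theta$. We have not determined its exact value.
\end{remark}

By \cite{OS2}, the space $X$ of Corollary 3.1 has an equivalent norm in which no normalized weakly null sequence generates a spreading model $1$-equivalent to the unit vector basis of $c_0$. Yet no renorming can keep these spreading models uniformly away from $c_0$, even if only one is required in each subspace.

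\begin{cor}
Let $X$ be the space of Corollary 3.1, let $|\cdot|$ be an equivalent norm on $X$, and let $\eta>0$. Then $(X,|\cdot|)$ has a subspace in which every spreading model of every normalized weakly null sequence is $(1+\eta)$-equivalent to the unit vector basis of $c_0$.
\end{cor}

\begin{proof}
Take $Z\subseteq X_{\theta_n}$ as in part c) of the Main Theorem. A normalized weakly null sequence in $Z$ has a subsequence which is a small perturbation of a block basis. By \eqref{c0} and $1$-unconditionality, its spreading model $(e_i)$ satisfies
\[
(1+\ep)^{-1}\max|a_i|\le\Big|\sum a_ie_i\Big|\le(1+\ep)\theta_n^{-1}\max|a_i| .
\]
Choose $\ep$ small and $n$ large.
\end{proof}

Finally we pass from vectors to sequences. Let $\mathcal A$ be a set of normalized block bases which is analytic for the product of the norm topologies. Gowers' theorem \cite{G2} states the following. If every block subspace contains a member of $\mathcal A$ and $\delta>0$, then there is a block subspace $Y$ in which the second player has a winning strategy for this game. At move $n$ the first player names a block subspace of $Y$ and the second picks a unit vector $x_n$ in it. The second player wins if $\sup_n\|x_n-x_n'\|\le\delta$ for some $(x_n')\in\mathcal A$.

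Gowers used \cite{G1} to strengthen this conclusion in $c_0$. The same idea removes the game in $X_\theta$.

\begin{cor}
Let $\ep$ and $\theta$ be as in the Main Theorem, and let $\mathcal A$ be an analytic set of normalized block bases of $X_\theta$. Then there is a block basis $(v_j)$ such that one of the following holds.
\begin{itemize}
\item[1)] No normalized block basis of $(v_j)$ belongs to $\mathcal A$.
\item[2)] For every normalized block basis $(x_n)$ of $(v_j)$ there is $(x_n')\in\mathcal A$ with $\sup_n\|x_n-x_n'\|\le\ep$.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that 1) holds for no block basis. Fix $Y$ and a winning strategy as above, with $\delta=1-\theta$. At each position $\pi$ retain countably many moves of the first player, chosen so that the set $D_\pi$ of replies to them is dense in the set of all replies at $\pi$. This leaves a countable tree of positions. The closure of each $D_\pi$ meets the sphere of every block subspace of $Y$.

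Given a block subspace of $Y$, cover its sphere by $\{x:\dist(x,D_\pi)\le105\,\delta\}$ and the complement of this set, and apply Lemma 2.7. The complement cannot be the set selected, since it has distance at least $105\,\delta$ from the closure of $D_\pi$. So $\dist(x,D_\pi)\le209\,\delta$ on the sphere of a further block subspace. By diagonalization there is a block basis $(b_n)$ such that, for every $\pi$, this inequality holds on the sphere of some tail $[b_n:n\ge n_\pi]$.

Choose a subsequence $(v_j)$ of $(b_n)$ and finite sets of positions $\Pi_0\subseteq\Pi_1\subseteq\cdots$ as follows. Let $\Pi_0$ consist of the initial position. Given $\Pi_{j-1}$, take $v_j$ after $v_{j-1}$ and in the tail belonging to each $\pi\in\Pi_{j-1}$. For each $i\le j$ and $\pi\in\Pi_{i-1}$, compactness gives finitely many replies in $D_\pi$ such that every unit vector of $[v_i,\dots,v_j]$ is within $210\,\delta$ of one of them. Add the resulting positions to $\Pi_{j-1}$ to form $\Pi_j$.

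By induction, every normalized block basis of $(v_j)$ is termwise within $210\,\delta$ of the outcome of a play which follows the strategy. It is therefore termwise within $211\,\delta\le\ep$ of a member of $\mathcal A$.
\end{proof}

\end{document}
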